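# Topological types and the canonical stratification of simply laced Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the coarsest topologically trivial stratification of every Schubert variety $X_w$ for a complex reductive group of type $A$, $D$ or $E$. Its strata are smooth open subsets of Schubert varieties, and they are given by a rule involving only the squares of the Bruhat graph. It satisfies Whitney's conditions, so it is also the canonical Whitney stratification. Its first two layers are the smooth locus and the generic parts of the components of the singular locus. We also characterize the strata by Kazhdan–Lusztig polynomials, and show that in type $D_4$ the polynomials of $X_w$ alone do not suffice.

## Introduction

The aim of this paper is to find all the places where the singularity of a Schubert variety changes its topological type. For $GL_n$, Cortez [Co] described the components of the singular locus and the singularity at a general point of each. This leaves two questions. How far along a component does the generic singularity persist? Where do the subsequent singularities appear? We answer both over $\mathbb C$, at every depth and for all simply laced groups.

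Let $G$ be a connected complex reductive group with simply laced root system, $B$ a Borel subgroup and $W$ the Weyl group. For $w\in W$, let $e_w=wB\in G/B$, $C_w=Be_w$ and $X_w=\overline{C_w}$. The Kazhdan–Lusztig polynomials are denoted $P_{u,w}$, with $P_{u,w}=0$ when $u\not\le w$.

The Bruhat graph has an *edge* $u\to v$ when $vu^{-1}$ is a reflection and $\ell(u)<\ell(v)$. The edge is a *cover* if $\ell(v)=\ell(u)+1$. Given two distinct covers $u\to v$ and $u\to u'$, we say that $y$ *closes the square* if there are edges $v\to y$ and $u'\to y$:
$$\begin{array}{ccc}u'&\longrightarrow&y\\ \uparrow&&\uparrow\\ u&\longrightarrow&v\end{array}$$

Fix $w$. We define the *neutral* covers of $[1,w]$ by descending induction on the length of their source. Write $u'\leadsto y$ if a chain of neutral covers leads from $u'$ to $y$.

> A cover $u\to v\le w$ is **neutral** if, for every other cover $u\to u'\le w$, the square is closed by some $y$ with $u'\leadsto y$.

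An element $x\le w$ is *essential* if no neutral cover starts at $x$. For instance, take $w=3412$ and $u=1324$. The four covers of $u$ below $w$ form two pairs, $\{3124,1423\}$ and $\{2314,1342\}$, whose squares cannot be closed below $w$. Hence $u$ is essential.

**Main theorem.**

1. *For $u\le w$, all maximal chains of neutral covers starting at $u$ end at the same essential element $\bar u$. It is the smallest essential element $\ge u$.*
2. *For $x$ essential, $S_x=\bigcup_{\bar u=x}C_u$ is a smooth open subset of $X_x$. The $S_x$ form a Whitney stratification of $X_w$.*
3. *The $S_x$ are the connected components of the sets of points at which $X_w$ has a given germ up to homeomorphism. In particular, every Whitney stratification of $X_w$ with connected strata refines this one.*
4. *For $u\le v\le w$, the following are equivalent:*
   - (i) $\bar u=\bar v$;
   - (ii) *the germs $(X_w,e_u)$ and $(X_w,e_v)$ are homeomorphic;*
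   - (iii) *$P_{u,x}=P_{v,x}$ for every essential $x>u$.*

The smooth locus is $S_w$, and the components of the singular locus are the $X_x$ with $x$ maximal among the essential elements other than $w$. The generic singularity along such a component persists topologically exactly on $S_x$. The deeper strata cannot in general be found by taking iterated singular loci (Example 3.6), nor from the polynomials $P_{u,w}$ alone (Example 3.7).

In Section 2 we partition $X_w$ by topological type. In Section 3 we show, by descending induction, that this partition satisfies Whitney's conditions and obeys the rule above. The induction rests on two propositions, proved in Section 4. The main step concerns the coordinate that a cover defines on the transversal slice. The squares force this function to have no stratified critical point outside the origin, and the action of a coroot then yields Verdier's inequality.

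The components of the singular locus in type $A$ were found independently by Cortez [Co], Billey and Warrington [BW], Kassel, Lascoux and Reutenauer [KLR], and Manivel [Ma1]. The generic singularities are described in [Co, Ma2], and in [BP] for the (co)minuscule case. For Schubert varieties in Grassmannians, the intrinsic stratification was determined by Buoncristiano and Veit [BV]. Deeper points in type $A$ are studied in [Wo, BLZ] when $P_{1,w}(1)\le3$. Dou [Do] has shown that their local divisor classes are detected at the generic singular points, and that this fails in type $D$.

The case $v=w$ of the theorem contains the result of Deodhar [De] and Peterson (see [CK]) that rationally smooth points are smooth in simply laced type. We do not use that result. We do use Peterson's idea of taking limits along torus-stable curves, applied here to all the strata, and a positivity theorem of Billey and Braden [BB].

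The theorem concerns homeomorphism and Whitney regularity. It does not assert that the germs along a stratum are analytically isomorphic, and it does not reprove the list of cones in [Co]. Groups with two root lengths are not covered (Remark 3.8).

## 1. Notation and background

### 1.1. Roots and covers

Let $T\subset B$ be a maximal torus, $\Phi\supset\Phi^+$ the roots, and $\mathfrak n=\bigoplus_{\gamma\in\Phi^+}\mathfrak g_\gamma$. We normalize $(\gamma,\gamma)=2$, so that $(\gamma,\alpha)\in\{-1,0,1\}$ for $\gamma\ne\pm\alpha$. Put
$$\Phi(u)=\Phi^+\cap u\Phi^+.$$
The edges starting at $u$ are the $u\to s_\alpha u$ with $\alpha\in\Phi(u)$. We call $\alpha$ the *label* of the edge.

**Lemma 1.1.** *Let $\alpha\in\Phi(u)$.*

(a) *If $u\to s_\alpha u$ is a cover, there is a cocharacter $\lambda$ of $T$ which vanishes on $\alpha$ and is positive on $\Phi(u)\setminus\{\alpha\}$. In particular, $\alpha$ is not a sum of two elements of $\Phi(u)$.*

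(b) *If it is not a cover, then $\alpha$ is a sum of two elements of $\Phi(u)$.*

*Proof.* (a) Take a reduced word $s_1\cdots s_m$ of $s_\alpha u$. Deleting a suitable letter $s_i$ gives a reduced word of $u$, and $\alpha$ is the image under $a=s_1\cdots s_{i-1}$ of the simple root of $s_i$. As $a$ is a prefix of $u$, we have $\Phi(u)\subset a\Phi^+$. Since $\alpha$ is simple in the positive system $a\Phi^+$, the cocharacter exists.

(b) We compute $\ell(s_\alpha u)-\ell(u)=|\Phi(u)|-|\Phi(s_\alpha u)|$ along the orbits of $s_\alpha$ in $\Phi$. The orbit $\{\pm\alpha\}$ contributes $1$, and the roots orthogonal to $\alpha$ contribute $0$. An orbit $\{\gamma,\gamma+\alpha\}$ contributes $1$ if $-\gamma$ and $\gamma+\alpha$ both lie in $\Phi(u)$, and $0$ otherwise. ∎

### 1.2. Transversals

Let $\mathcal N_u=\exp\big(\bigoplus_{\gamma\in\Phi(u)}\mathfrak g_{-\gamma}\big)e_u$. It is an affine space with origin $e_u$ and coordinates $x_\gamma$, $\gamma\in\Phi(u)$, on which $T$ acts diagonally. The punctured $x_\gamma$-axis lies in $C_{s_\gamma u}$.

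A standard open neighbourhood of $e_u$ is isomorphic to $C_u\times\mathcal N_u$, in such a way that each $B$-stable subset $Z$ corresponds to $C_u\times(Z\cap\mathcal N_u)$; see [KL1, Lemma A4]. This neighbourhood meets only the cells $C_z$ with $z\ge u$. We put $\mathcal N_{u,w}=\mathcal N_u\cap X_w$.

### 1.3. Kazhdan–Lusztig polynomials

The total dimension of the local rational intersection cohomology of $X_x$ at $e_u$ is $P_{u,x}(1)$ [KL2]. For $u\le v$, the polynomial $P_{u,x}-P_{v,x}$ has nonnegative coefficients [BM, Corollary 3.7]. We refer to this as *monotonicity*.

Let $\Pi$ be a plane spanned by two roots, and let $W'$ be generated by the reflections in the roots of $\Pi$. The edges with labels in $\Pi$ make each coset $W'u$ into a copy of the Bruhat graph of $W'$, which has type $A_1\times A_1$ or $A_2$. Let $\preceq$ be the order they generate. For every $x\in W$ there are integers $a_y\ge0$ such that
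$$P_{z,x}(1)=\sum_{y\in W'u,\ y\succeq z}a_y\qquad\text{for all }z\in W'u.\tag{1}$$
This is the formula established by hyperbolic localization in the proof of [BB, Theorem 4], given that the nonzero Kazhdan–Lusztig polynomials of $W'$ equal $1$.

### 1.4. Whitney conditions

Let $X$ be an equidimensional subvariety of a smooth variety. For $p\in X$, let $M(X,p)$ be the sequence of multiplicities of the generic local polar varieties of $X$ at $p$. It depends only on the analytic germ, and its first term is the multiplicity of $X$ at $p$. Let $Y\subset X$ be smooth, connected and locally closed. We use three classical results.

- **(W1)** The pair $(X^{\rm reg},Y)$ satisfies Whitney's conditions if and only if $M(X,\cdot)$ is constant on $Y$ [Te, Chapter V, Theorem 1.2].
- **(W2)** Suppose that, in local coordinates, the distance from each unit vector of $T_qY$ to $T_pX$ is at most $C\|p-q\|$, for all $p\in X^{\rm reg}$ and $q\in Y$. Then $(X^{\rm reg},Y)$ satisfies Whitney's conditions [Ve, §1].
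- **(W3)** The germs of a Whitney stratified variety at two points of a connected stratum are homeomorphic [Mat].

Recall also that Whitney's condition (a) for a stratification says that the union of the conormal bundles of the strata is closed.

## 2. The partition by topological type

From now on $w$ is fixed. For $u,v\le w$, write $u\approx v$ if the germs $(X_w,e_u)$ and $(X_w,e_v)$ are homeomorphic. Call $x\le w$ *generic* if it is maximal in its $\approx$-class. The generic elements will turn out to be the essential ones.

**Proposition 2.1.** *If $u\le v\le w$ and $u\approx v$, then $P_{u,x}=P_{v,x}$ for every generic $x$.*

*Proof.* Let $x_1,\dots,x_r$ be the maximal elements of the class of $x$. Let $Z^\circ\subset X_w$ be the union of the cells indexed by this class. Its closure is $Z=\bigcup_i X_{x_i}$. Every homeomorphism between open subsets of $X_w$ preserves $Z^\circ$, and hence $Z$.

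Near $e_{x_i}$, the set $Z^\circ$ coincides with $C_{x_i}$. So the $x_i$ all have the same length, and $Z$ is equidimensional. The intersection complex of $Z$ is the direct sum of those of its components, and it is a topological invariant [GM]. Since $(Z,e_u)$ and $(Z,e_v)$ are homeomorphic germs, possibly empty, we get
$$\sum_iP_{u,x_i}(1)=\sum_iP_{v,x_i}(1).$$
Monotonicity gives $P_{u,x_i}=P_{v,x_i}$ for each $i$. ∎

**Corollary 2.2.** *For each $u\le w$ there is a smallest generic element $\hat u\ge u$. For $u\le v\le w$, one has*
$$u\approx v\iff v\le\hat u\iff\hat v=\hat u.$$

*Proof.* Choose $\hat u\ge u$ maximal in the class of $u$. If $x\ge u$ is generic, then $P_{\hat u,x}=P_{u,x}\ne0$, so $\hat u\le x$. This proves the first assertion, and the second equivalence follows from it.

If $\hat v=\hat u$, then $u\approx\hat u\approx v$. If $u\approx v$, then $P_{v,\hat u}=P_{u,\hat u}\neq0$, so $v\le\hat u$. ∎

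For $x$ generic, put $\hat S_x=\bigcup_{\hat u=x}C_u$. We call these sets the *strata*. By the corollary, $\hat S_x$ is open in $X_x$, and $X_x$ is the union of the $\hat S_{x'}$ with $x'\le x$ generic. Near $e_u$, the points having the same topological type as $e_u$ are those of $\hat S_{\hat u}$. Thus the strata are the connected components of the sets of constant topological type.

## 3. Squares and equisingularity

**Definition 3.1.** A cover $u\to v\le w$ *satisfies* $(\square)$ if, for every other cover $u\to u'\le w$, the square is closed by some $y\le w$ with $y\approx u'$.

For $u\le w$, let $O_u=\bigcup_{u<z\le w}C_z$. Both $O_u$ and $O_u\cup C_u$ are open in $X_w$.

**Proposition 3.2.** *Let $u\to v\le w$ be a cover such that $P_{u,x}=P_{v,x}$ for every generic $x>u$. Then it satisfies $(\square)$.*

**Proposition 3.3.** *Suppose that the strata induce a Whitney stratification of $O_u$, and let $u\to v\le w$ be a cover satisfying $(\square)$. Then for every generic $x>u$,*
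$$v\le x\qquad\text{and}\qquad M(X_x,e_u)=M(X_x,e_v).$$

The proofs are given in Section 4. We first deduce the theorem.

*Proof of the main theorem.* We prove two statements by descending induction on $u\le w$.

- (A) For every generic $x\ge u$, one has $M(X_x,e_u)=M(X_x,e_{\hat u})$.
- (B) A cover $u\to v\le w$ satisfies $(\square)$ if and only if $u\approx v$.

Both are trivial for $u=w$. Let $u<w$, and assume them for all larger elements.

By (A) and $B$-invariance, each function $M(X_x,\cdot)$, with $x$ generic, is constant on each stratum of $O_u$ contained in $X_x$. In particular, $X_x$ has multiplicity one along $\hat S_x\cap O_u$, so this stratum is smooth. By (W1), the strata induce a Whitney stratification of $O_u$. Thus Proposition 3.3 is available.

If $u\approx v$, then $(\square)$ holds by Propositions 2.1 and 3.2. Conversely, assume $(\square)$. By Proposition 3.3, every generic $x>u$ satisfies $x\ge\hat v$, and
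$$M(X_x,e_u)=M(X_x,e_v)=M(X_x,e_{\hat v}).\tag{2}$$
It follows that
$$Y:=C_u\cup(\hat S_{\hat v}\cap O_u)=X_{\hat v}\cap(O_u\cup C_u).$$
This variety is connected, and it is smooth by (2) with $x=\hat v$. By (2) and (W1), $Y$ and the other strata of $O_u$ form a Whitney stratification of $O_u\cup C_u$. Hence $u\approx v$ by (W3). This proves (B).

Statement (A) is trivial if $u=\hat u$. Otherwise, choose a cover $u\to v\le\hat u$. It satisfies $(\square)$ and $\hat v=\hat u$, so (2) gives (A). The induction is complete.

By (A) and (W1), the strata are smooth and form a Whitney stratification of $X_w$.

Next, a cover $u\to v$ is neutral if and only if $u\approx v$. Indeed, suppose this is known for all sources larger than $u$. For $u<u'\le y\le w$, Corollary 2.2 then shows that $u'\leadsto y$ is equivalent to $u'\approx y$. So neutrality of $u\to v$ is the same as $(\square)$, and (B) applies.

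Consequently $\bar u=\hat u$, the essential elements are the generic ones, and $S_x=\hat S_x$. With Section 2 and (W3), this proves parts 1–3, as well as (i) ⇔ (ii) ⇒ (iii).

Finally, assume (iii) with $u<v$, and choose a cover $u\to v_1\le v$. By monotonicity and Proposition 3.2 it satisfies $(\square)$, so $\bar u>u$. Now (iii) with $x=\bar u$ gives $v\le\bar u$, which is (i). ∎

**Corollary 3.4.** *Let $u\le v\le w$.*

(a) *If $(X_w,e_u)$ and $(X_w,e_v)$ are homeomorphic, they have the same multiplicity and the same polar multiplicities.*

(b) *Whether they are homeomorphic depends only on the abstract poset $[u,w]$ with its marked element $v$.*

*Proof.* Part (a) is statement (A) for $x=w$. For (b), the rule uses only the Bruhat graph on $[u,w]$, and this graph is determined by the poset [Dy]. ∎

For the first layer the recursion disappears.

**Corollary 3.5.** *Let $u<w$, and suppose that $X_w$ is smooth at $e_z$ whenever $u<z\le w$. Then $X_u$ is a component of $\operatorname{Sing}X_w$ if and only if, for every cover $u\to v\le w$, there is another cover $u\to u'\le w$ such that no $y\le w$ closes the square.*

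*Proof.* All the elements of $(u,w]$ index cells of $S_w$. So $u'\leadsto y$ whenever $u<u'\le y\le w$, and the stated condition says that $u$ is essential. ∎

**Example 3.6.** Let $G=GL_6$ and $w=526413$, so that
$$X_w=\{V^\bullet\mid V^2\subset\mathbb C^5,\ \mathbb C^2\subset V^5,\ V^2\cap\mathbb C^2\ne0\}.$$
The singular locus is $X_{216543}=\{V^2=\mathbb C^2\}$, which is itself smooth. It contains $X_{215436}$, where moreover $V^5=\mathbb C^5$.

By [Co, §3.2], the transversal at $215436$ consists of the pairs $(A,\nu)$, with $A$ a $3\times2$ matrix of rank at most one and $\nu$ a row vector such that $\nu A=0$. Choosing a line between $\operatorname{Im}A$ and $\ker\nu$ gives a small resolution. Its fibre is $\mathbb P^2$ over the origin and $\mathbb P^1$ over the other singular points. Thus
$$P_{215436,w}=1+q+q^2,\qquad P_{216543,w}=1+q.$$
Hence $215436$ is essential, although iterating the singular locus does not detect it.

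**Example 3.7.** We show that (iii) cannot be reduced to the case $x=w$. Let $G=SO_8$, with $s_2$ attached to the central node, and take
$$w=w_0s_1s_3s_4,\qquad u=s_2s_3s_4s_2.$$
Then $X_w$ is the intersection of the three Schubert divisors attached to the end nodes.

*The transversal.* Write $\mathbb C^8=\mathbb C\varepsilon\oplus\bigwedge^2\mathbb C^4\oplus\mathbb C\varepsilon'$, with $\varepsilon,\varepsilon'$ a hyperbolic pair, and let $c_1,\dots,c_4$ be the basis of $\mathbb C^4$. In the Levi subgroup of type $A_3$, the element $u$ is $3412$. So a point of $\mathcal N_u$ consists of a vector $\omega\in\bigwedge^2\mathbb C^4$ and a flag with
$$V^1=\langle c_3+b'c_4\rangle,\quad V^2=\langle c_3,c_4\rangle,\quad V^3=\langle c_3,c_4,c_1+bc_2\rangle.$$
The corresponding isotropic line is spanned by $\varepsilon+\omega-\frac12(\omega,\omega)\varepsilon'$. The two maximal isotropic spaces are obtained by adding the vectors $l-(l,\omega)\varepsilon'$, for $l$ in $L=V^1\wedge\mathbb C^4$ or in $L=\bigwedge^2V^3$.

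Such a space meets its standard counterpart $\mathbb C\varepsilon\oplus L_0$ exactly when $\omega$ is orthogonal to the line $L\cap L_0$. Thus the three divisors say that $\omega$ is isotropic, and orthogonal to $c_1\wedge(c_3+b'c_4)$ and to $(c_1+bc_2)\wedge c_3$.

Put $\omega_{ij}=(\omega,c_i\wedge c_j)$ and $(a,a',p,p',f)=(\omega_{12},-\omega_{34},\omega_{14},\omega_{23},\omega_{24})$. Eliminating $\omega_{13}$, we find the fivefold
$$\mathcal N_{u,w}=\{\,bp'=b'p,\quad aa'=p'(p+fb)\,\}\subset\mathbb C^7.$$
Let $C_v$ be the cell containing the punctured $f$-axis.

*The polynomials agree.* Introduce a line $[\sigma_0:\sigma_1]\in\mathbb P^1$ with $(b,p)=t(\sigma_0,\sigma_1)$ and $(b',p')=t'(\sigma_0,\sigma_1)$. The remaining equation is
$$aa'=t\,t'\,\sigma_1(\sigma_1+f\sigma_0),$$
and its four factors $z_i$ on the right define smooth divisors with normal crossings. Blowing up successively the divisors $a=z_i=0$ resolves this hypersurface. Over a point where $a=a'=0$ and $k$ factors vanish, the fibre is a chain of $k-1$ projective lines.

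Let $\pi$ be the resulting resolution of $\mathcal N_{u,w}$. Over every point of the $f$-axis $D$, the fibre has exactly one component of dimension two, and its Euler characteristic is $2\cdot2+1+1=6$. The other nontrivial fibres are curves, lying over a set of dimension two. So $\pi$ is semismall, and the decomposition theorem gives
$$R\pi_*\mathbb Q[5]=IC(\mathcal N_{u,w})\oplus\mathbb Q_D[1].$$
Hence $P_{u,w}(1)=P_{v,w}(1)=5$, and $P_{u,w}=P_{v,w}$ by monotonicity.

*The germs differ.* Where $bb'\ne0$, put $s=p/b=p'/b'$. The equation becomes $aa'=bb's(s+f)$. So the $(b,b')$-plane consists of singular points. The singular locus has dimension at most two, so this plane is one of its components. It does not contain $D$. Thus some essential $x$ has $u<x$ and $v\not\le x$, and the germs at $e_u$ and $e_v$ are not homeomorphic.

**Remark 3.8.** The theorem is false as stated when there are two root lengths. In type $B_2$ there is an interval $[u,w]$ of length two whose transversal is the quadric cone $ab=c^2$. Both covers of $u$ are neutral and $P_{u,w}=1$, but $X_w$ is not a topological manifold at $e_u$.

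## 4. Proof of Propositions 3.2 and 3.3

### 4.1. Closing the squares

*Proof of Proposition 3.2.* Let $u\to u'\le w$ be another cover, and put $x=\widehat{u'}$. Apply (1) to the plane spanned by the labels of the two covers. In the coset $W'u$, both $v$ and $u'$ cover $u$, so $u'\not\succeq v$. Therefore
$$0=P_{u,x}(1)-P_{v,x}(1)=\sum_{y\succeq u,\ y\not\succeq v}a_y\ \ge\ a_{u'}.$$
Thus $a_{u'}=0$.

Since $P_{u',x}(1)>0$, there is $y_1\succ u'$ with $a_{y_1}>0$. By (1) again, $P_{y_1,x}(1)>0$, so $y_1\le x$. Choose $y\preceq y_1$ covering $u'$ in the coset. In a dihedral group, any two elements of consecutive lengths are joined by an edge, so $y$ closes the square. Finally, $u'\le y\le\widehat{u'}$ gives $y\approx u'$. ∎

### 4.2. Limits of conormal spaces

For the rest of the paper we assume the hypotheses of Proposition 3.3, and write $v=s_\alpha u$.

Identify the cotangent space of $G/B$ at $gB$ with $\operatorname{Ad}(g)\mathfrak n$. The strata are $B$-stable, so their conormal spaces also lie in $\mathfrak n$. For $u<y\le w$, the conormal space of the stratum at $e_y$ is $T$-stable. It therefore equals
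$$\bigoplus_{\gamma\in K(y)}\mathfrak g_\gamma\qquad\text{for a subset }K(y)\subset\Phi(y).$$
If $\gamma\in\Phi(y)$ and $s_\gamma y\approx y$, the $x_\gamma$-axis of $\mathcal N_y$ lies in the stratum, so $\gamma\notin K(y)$.

Let $\beta$ be a root and $K\subset\Phi\setminus\{\pm\beta\}$. Let $\tau_\beta K$ be obtained from $K$ by replacing $\gamma$ with $\gamma+\beta$ whenever $\gamma+\beta$ is a root not in $K$. This is the conormal form of Peterson's translation [CK]. It preserves inclusions.

Consider an edge $y\to y'=s_\beta y$ with $u\le y$ and $y'\le w$. Let $E_\beta$ span $\mathfrak g_\beta$. The points $\exp(tE_\beta)e_{y'}$, for $t\ne0$, form the punctured $x_\beta$-axis of $\mathcal N_y$, and they tend to $e_y$ as $t\to\infty$. The conormal spaces of the stratum at these points are
$$\exp(t\operatorname{ad}E_\beta)\bigoplus_{\gamma\in K(y')}\mathfrak g_\gamma,\qquad\text{with limit}\qquad\bigoplus_{\gamma\in\tau_\beta K(y')}\mathfrak g_\gamma.\tag{3}$$
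Whitney's condition (a) on $O_u$ therefore gives
$$\tau_\beta K(y')\subset K(y)\qquad\text{if }y>u.\tag{4}$$

**Lemma 4.1.** *For every edge $u\to s_\beta u\le w$, one has $\alpha\notin\tau_\beta K(s_\beta u)$.*

*Proof.* Suppose otherwise, and choose a counterexample $u'=s_\beta u$ of minimal length. Put $K=K(u')$. Clearly $\beta\ne\alpha$.

**1. The edge $u\to u'$ is a cover.** Let $\Pi$ be the plane spanned by $\alpha$ and $\beta$. By $(\square)$ there is $y=s_\gamma u'=s_{\gamma'}v$ with $\gamma\in\Phi(u')$ and $y\approx u'$. Thus $\gamma\notin K$. Moreover $s_{\gamma'}s_\gamma=s_\alpha s_\beta$ is a nontrivial rotation of $\Pi$, so $\gamma\in\Pi$.

- If $(\alpha,\beta)=0$, then $\gamma=\alpha$, so $\alpha\notin\tau_\beta K$.
- If $(\alpha,\beta)=-1$, then $\gamma$ is $\alpha$ or $\alpha+\beta$. But $\alpha\in\tau_\beta K$ would require both of these roots to lie in $K$.
- If $(\alpha,\beta)=1$, then $\Phi(u)\cap\Pi=\{\alpha,\beta\}$ by Lemma 1.1(a). So $u'$ has length two in its coset of type $A_2$, and $\Phi(u')\cap\Pi=\{\gamma\}$. Hence $K\cap\Pi$ is empty, and $\alpha\notin\tau_\beta K$.

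Each case is a contradiction.

**2. The edge $u\to u'$ is not a cover.** By Lemma 1.1(b), $\beta=\beta_1+\beta_2$ with $\beta_i\in\Phi(u)$. Put $r_i=s_{\beta_i}$ and $\tau_i=\tau_{\beta_i}$. The coset $\langle r_1,r_2\rangle u$ has smallest element $u$ and largest element $u'$. It contains the paths
$$r_1u\xrightarrow{\beta_2}r_2r_1u\xrightarrow{\beta_1}u',\qquad r_1u\xrightarrow{\beta}r_1r_2u\xrightarrow{\beta_2}u',$$
and those obtained by exchanging the indices. By (4),
$$K(r_1u)\supset\tau_2\tau_1K\cup\tau_\beta\tau_2K,\qquad K(r_2u)\supset\tau_1\tau_2K\cup\tau_\beta\tau_1K.\tag{5}$$
We show that $\alpha\in\tau_iK(r_iu)$ for some $i$, which contradicts minimality.

The set $\Phi(u')$ contains no root of the plane of $\beta_1$ and $\beta_2$, so $\alpha$ is not in that plane. If $\alpha$ is orthogonal to it, then $\alpha\in K$, and (5) gives $\alpha\in\tau_1K(r_1u)$.

Otherwise, the scalar products of $\alpha$ with $\beta_1,\beta_2,\beta$ lie in $\{-1,0,1\}$ and are not all zero. After exchanging the indices if necessary, the orbit of $\alpha$ under $\langle r_1,r_2\rangle$ then consists of three roots
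$$a,\qquad b=a+\beta_1,\qquad c=a+\beta.$$
On this orbit, $\tau_1$ moves $a$ to $b$, $\tau_2$ moves $b$ to $c$, and $\tau_\beta$ moves $a$ to $c$, whenever the target is vacant.

- If $\alpha=c$, then $K$ contains $a$ or $c$. So $c\in\tau_2\tau_1K\subset K(r_1u)$, and $c\in\tau_1K(r_1u)$.
- If $\alpha=b$, then $b\in K$. So $c\in\tau_1\tau_2K$ and $b\in\tau_\beta\tau_1K$. Both roots lie in $K(r_2u)$, whence $b\in\tau_2K(r_2u)$.
- If $\alpha=a$, then $a,c\in K$. So $b\in\tau_2\tau_1K$ and $a\in\tau_\beta\tau_2K$. Both roots lie in $K(r_1u)$, whence $a\in\tau_1K(r_1u)$. ∎

### 4.3. Critical points on the transversal

Write $\mathcal N=\mathcal N_u$ and $0=e_u$. By §1.2, the strata induce a Whitney stratification of $\mathcal N_{u,w}\setminus\{0\}$. Let $\Lambda$ be the union of its conormal bundles in $\mathcal N$. It is closed in $T^*(\mathcal N\setminus\{0\})$.

Write covectors as $\eta=\sum\eta_\gamma\,dx_\gamma$. The set $\Lambda$ is stable under scaling of $\eta$. For every cocharacter $\mu$ and every $s\ne0$, it is also stable under
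$$x_\gamma\mapsto s^{\langle\gamma,\mu\rangle}x_\gamma,\qquad\eta_\gamma\mapsto s^{-\langle\gamma,\mu\rangle}\eta_\gamma.\tag{6}$$

Let $D$ be the $x_\alpha$-axis, and put $\delta(p)=\max_{\gamma\ne\alpha}|x_\gamma(p)|$. We use maximum norms, so $\delta$ is the distance to $D$.

**Lemma 4.2.** *The point $(0,dx_\alpha)$ is not in the closure of $\Lambda$.*

*Proof.* We first show that the critical set
$$Z=\{p\in\mathcal N\setminus\{0\}\mid(p,dx_\alpha)\in\Lambda\}$$
is empty. It is $T$-stable and closed in $\mathcal N\setminus\{0\}$. The quotient of $\mathcal N\setminus\{0\}$ by a regular dominant cocharacter is a weighted projective space. Its $T$-fixed points are the coordinate axes, because distinct positive roots are not proportional. So if $Z$ is nonempty, Borel's fixed point theorem shows that it contains a punctured $x_\beta$-axis. In that case $s_\beta u\le w$.

By transversality, the conormal spaces in $\mathcal N$ along this axis are the isomorphic images, under restriction, of the conormal spaces in $G/B$. The limit (3) of the latter lies in $\mathfrak n\cap\operatorname{Ad}(u)\mathfrak n$. This space restricts isomorphically onto $T_0^*\mathcal N$, with $\mathfrak g_\gamma$ mapping onto $\mathbb C\,dx_\gamma$. Hence the conormal spaces in $\mathcal N$ tend to the span of the $dx_\gamma$ with $\gamma\in\tau_\beta K(s_\beta u)$. They all contain $dx_\alpha$, so their limit does too. This contradicts Lemma 4.1, and $Z$ is empty.

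Now suppose that a sequence $(p^{(n)},\eta^{(n)})\in\Lambda$ tends to $(0,dx_\alpha)$. The punctured axis $D\setminus\{0\}$ lies in a single stratum, so $\eta_\alpha$ vanishes on the part of $\Lambda$ above it. Thus $0<\delta(p^{(n)})<1$ for large $n$.

Apply (6) with the cocharacter $\lambda$ of Lemma 1.1(a), choosing $s_n>1$ so that the new point has $\delta=1$. This leaves $x_\alpha$ and $\eta_\alpha$ unchanged, and it does not increase the other $|\eta_\gamma|$. A subsequence of the new sequence therefore converges to $(p,dx_\alpha)$ with $\delta(p)=1$. Then $p\in Z$, a contradiction. ∎

### 4.4. Verdier's inequality

The coroot $\alpha^\vee$ turns Lemma 4.2 into a linear estimate.

**Lemma 4.3.** *There is a constant $C$ such that*
$$|\eta_\alpha|\le C\,\delta(p)\,\|\eta\|$$
*for all $(p,\eta)\in\Lambda$ with $p$ sufficiently close to $0$.*

*Proof.* Otherwise there are $(p^{(n)},\eta^{(n)})\in\Lambda$ with $p^{(n)}\to0$, $\|\eta^{(n)}\|=1$ and
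$$\epsilon_n:=|\eta^{(n)}_\alpha|>n^2\,\delta(p^{(n)}).$$
Put $s_n=\epsilon_n/n$, so that $0<s_n\le1$. Apply (6) with $\mu=\alpha^\vee$ and $s=s_n$, and then multiply the covector by $s_n^2/\eta^{(n)}_\alpha$. We obtain a point $(p',\eta')\in\Lambda$ with
$$\eta'_\alpha=1,\qquad|x_\alpha(p')|\le|x_\alpha(p^{(n)})|.$$
For $\gamma\in\Phi(u)\setminus\{\alpha\}$ we have $-1\le(\gamma,\alpha)\le1$. Hence
$$|x_\gamma(p')|\le\frac{\delta(p^{(n)})}{s_n}<\frac1n,\qquad|\eta'_\gamma|\le\frac{s_n^{\,2-(\gamma,\alpha)}}{\epsilon_n}\le\frac1n.$$
These points tend to $(0,dx_\alpha)$, contrary to Lemma 4.2. ∎

*Proof of Proposition 3.3.* Let $x>u$ be generic. The stratum $\hat S_x\cap(\mathcal N\setminus\{0\})$ is dense in $\mathcal N_{u,x}$. By Lemma 4.2, $x_\alpha$ does not vanish identically on it. Contracting a point with $x_\alpha\ne0$ by the cocharacter $\lambda$, we obtain a point of $D\setminus\{0\}$ in $\mathcal N_{u,x}$. Hence $D\subset\mathcal N_{u,x}$, and $v\le x$.

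By density, the inequality of Lemma 4.3 holds for all conormal vectors at smooth points $p$ of $\mathcal N_{u,x}$ near $0$. It says that the distance from $\partial/\partial x_\alpha$ to $T_p\mathcal N_{u,x}$ is at most a constant times $\delta(p)$. Since $\delta(p)\le\|p-q\|$ for every $q\in D$, this is the hypothesis of (W2).

Thus $(\mathcal N_{u,x}^{\rm reg},D)$ satisfies Whitney's conditions near $0$. Taking the product with $C_u$, we see that $(X_x^{\rm reg},C_u\times D)$ satisfies them near $e_u$. By (W1), $M(X_x,\cdot)$ is constant on $D$ near $e_u$. As $D\setminus\{0\}\subset C_v$, we conclude that $M(X_x,e_u)=M(X_x,e_v)$. ∎
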